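# Estimation of the microergodic parameter in spatial generalized linear models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spatial models in which a hidden Matérn field supplies the canonical parameters of an exponential family and the observation sites fill a bounded region. For every dimension $d$ and every smoothness $\nu>0$, the maximum likelihood estimator of the microergodic covariance parameter converges at rate $n^{-d/(4\nu+2d)}$. Its limit law is mixed normal with an explicit random information, and it is locally asymptotically minimax. The results cover binary and count responses. The bias produced by the nonlinear link is never computed: it is removed by change-of-measure arguments.

## 1. Introduction

Binary and count data collected at spatial locations are commonly analyzed with the generalized linear mixed model of Diggle, Tawn and Moyeed (1998). When the locations become dense in a fixed region, some parameters of the hidden field cannot be estimated consistently. Stein (1999) gives a systematic account of this regime.

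For Matérn fields in dimension at most three, Zhang (2004) showed that the variance and the range are not separately estimable. He singled out one combination of the two, the microergodic parameter. He proved that its maximum likelihood estimator (MLE) is consistent when the field is observed directly, and he examined the generalized linear model by simulation. To our knowledge, the rate and the limit law of the MLE for binary or count responses have remained unknown. The likelihood is then an $n$-dimensional integral that neither factorizes nor has a closed form.

This paper finds the rate and the limit law and shows that both are optimal. The starting point is an idea of Dou, Pollard and Zhou (2012). In functional regression for exponential families, they avoided a direct analysis of the bias caused by the link by changing to a nearby measure under which that bias is absent. We change measure to replace the likelihood by a nearly Gaussian one (Lemma 5), and again to show that the bias left by the nonlinearity cancels (Section 4.2).

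Let $D=[0,1]^d$. Fix $\nu>0$ and $\kappa>0$, and put $\alpha=\nu+d/2$. Under $\mathbb P_\theta$, the hidden field $Z$ is a continuous Gaussian process on $D$ with mean $\mu$ and covariance $e^\theta K$, where
$$
K(x,x')=(2\pi)^{-d}\int_{\mathbb R^d}\frac{e^{i\omega\cdot(x-x')}}{(\kappa^2+|\omega|^2)^{\alpha}}\,d\omega .
$$
If $\sigma^2$ is the variance of the field, then $e^\theta=(4\pi)^{d/2}\Gamma(\alpha)\Gamma(\nu)^{-1}\sigma^2\kappa^{2\nu}$. Thus $e^\theta$ is the microergodic parameter, up to a known constant. Given $Z$, the observations $y_1,\dots,y_n$ are independent, and $y_i$ has density $\exp\{yZ(x_i)-\psi(Z(x_i))\}$ with respect to a fixed probability measure $Q_0$. The sites $x_i$ have limiting density $f$.

Write $\ell_n$ for the log-likelihood of the $y_i$'s and $\hat\theta_n$ for a global maximizer over a compact interval $\Theta$. Define
$$
a=\frac{d}{2\nu+d},\qquad m=n^{a},
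$$
and, for a bounded function $z$ on $D$,
$$
I(\theta,z)=\frac{v_d}{(2\pi)^d}\,\frac{\pi a(1-a)}{2\sin(\pi a)}\int_D\bigl\{e^{\theta}f(x)\ddot\psi(z(x))\bigr\}^{a}dx. \tag{1}
$$
Here $v_d$ is the volume of the unit ball in $\mathbb R^d$. Let $\mathcal N$ be a standard normal variable independent of $Z$, and let $\rightsquigarrow$ denote convergence in distribution. We prove two theorems.

**Theorem 1** (Limit law of the MLE). *Assume the conditions of Section 2. Let $\theta$ be an interior point of $\Theta$ and let $\theta_n\to\theta$.*

(i) *Under $\mathbb P_{\theta_n}$,*
$$
\bigl(\sqrt m(\hat\theta_n-\theta_n),\,Z\bigr)\rightsquigarrow\bigl(I(\theta,Z)^{-1/2}\mathcal N,\,Z\bigr)\quad\text{in }\mathbb R\times C(D),
$$
*where the limiting field has its $\mathbb P_\theta$ law. Moreover $2\{\ell_n(\hat\theta_n)-\ell_n(\theta_n)\}\rightsquigarrow\chi^2_1$.*

(ii) *Take $\theta_n=\theta$. Suppose that the true mean differs from $\mu$ by an element of the Sobolev space $H^\alpha(D)$. If $d\le3$, the true value of $\kappa$ may also differ from the one used in $\ell_n$. Then both limits in* (i) *remain valid, with $Z$ distributed as the true field.*

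**Theorem 2** (Local minimax lower bound). *Under the same conditions, the model is locally asymptotically mixed normal at $\theta$, with rate $\sqrt m$ and information $I(\theta,Z)$. For every estimator sequence $T_n$ and every bounded, continuous, nondecreasing loss $\varpi$ on $[0,\infty)$,*
$$
\lim_{H\to\infty}\liminf_{n\to\infty}\sup_{|t-\theta|\le H/\sqrt m}\mathbb E_t\,\varpi\bigl(\sqrt m\,|T_n-t|\bigr)\ \ge\ \mathbb E_\theta\,\varpi\bigl(I(\theta,Z)^{-1/2}|\mathcal N|\bigr).
$$
*Equality holds for $T_n=\hat\theta_n$.*

The closest earlier results concern Gaussian data. Without noise the rate is $\sqrt n$; see Ying (1991), Du, Zhang and Mandrekar (2009), Wang and Loh (2011) and Kaufman and Shaby (2013). With additive Gaussian noise and $d=1$, $\nu=1/2$, the rate $n^{1/4}$ was found by Chen, Simpson and Ying (2000), and Gloter and Jacod (2001) obtained the efficiency bound for noisy diffusions. Tang, Zhang and Banerjee (2021) derived the rate $\sqrt m$ for Gaussian noise on regular grids, under assumptions on the eigenvalues of the covariance matrix. Loh and Sun (2023) and Li, Sun and Zhu (2024) used quadratic variations to obtain consistent estimators and posterior contraction rates in the Gaussian model. Those papers also estimate the noise variance, whereas our family has no unknown dispersion. For non-Gaussian responses, Jiang (2025) proved asymptotic normality of the MLE for crossed random effects, a model with no spatial structure.

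Section 2 lists the assumptions, and Section 3 describes the estimator and the devices used to analyze it. Section 4 proves Theorem 1, first with $\mu$ and $\kappa$ correctly specified and then without that restriction. Section 5 proves Theorem 2. The technical lemmas are proved in Section 6.

## 2. Regularity conditions

Put $N=\lceil n^{1/(2\alpha)}\rceil$, so that $N^d\asymp m$. We assume:

**(Ψ)** The measure $Q_0$ is not a point mass, and $\psi(z)=\log\int e^{zy}Q_0(dy)$ is finite for every real $z$.

**(Z)** The mean $\mu$ is continuous on $D$.

**(X)** The sites $x_1,\dots,x_n$, which may depend on $n$, are distinct and nonrandom. There is a continuous positive probability density $f$ on $D$ such that, for each fixed integer $j\ge1$,
$$
\max_Q\left|\frac{\#\{i:x_i\in Q\}}{n\int_Qf}-1\right|\to0,
$$
where $Q$ ranges over the partition of $D$ into $(jN)^d$ congruent cubes.

**Remark.** Condition (Ψ) makes $\psi$ smooth with $\ddot\psi>0$. It covers logistic and Poisson responses and Gaussian responses with known variance. No growth condition on $\psi$ is needed.

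**Remark.** The cubes in (X) contain of order $n^{1-a}$ sites each. Hence (X) holds for regular grids. By the Chernoff bound and the Borel–Cantelli lemma, it also holds for almost every i.i.d. sequence from $f$.

**Remark.** For $d=1$, $\nu=1/2$, $f\equiv1$ and Gaussian noise of variance $\varsigma^2$, formula (1) gives $I=e^{\theta/2}/(8\varsigma)$. This is the bound of Gloter and Jacod (2001). When $\ddot\psi$ is not constant, the information depends on the realized field.

**Remark.** The likelihood is maximized over $\theta$ only. The smoothness $\nu$ is known, and $\mu$ and $\kappa$ are held at working values. Theorem 1(ii) shows that wrong working values, within the stated limits, do not change the limit law. We do not treat joint maximization over these parameters, or noncanonical links.

## 3. Methodology

Let $K_n=[K(x_i,x_j)]$, and let $\Pi_t$ be the normal law on $\mathbb R^n$ with mean $\mu_n=(\mu(x_i))_{i\le n}$ and covariance $e^tK_n$. The density of the data with respect to $Q_0^n$ is
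$$
L_n(t)=\int\exp\Bigl\{\sum_{i\le n}\bigl(y_iz_i-\psi(z_i)\bigr)\Bigr\}\,\Pi_t(dz),\qquad \ell_n=\log L_n .
$$

We also need a crude estimator of the field. Partition $D$ into $N^d$ congruent cubes. On each cube $Q$, let $\hat Z$ be the point of $[-n,n]$ at which $\dot\psi$ is closest to the average $\bar y_Q$ of the responses in $Q$. Theorem 1 and Lemma 1 below give the studentized limit
$$
\{mI(\hat\theta_n,\hat Z)\}^{1/2}(\hat\theta_n-\theta)\rightsquigarrow N(0,1).
$$

The analysis uses a surrogate likelihood, which is never computed. Write $\|\cdot\|$ for the supremum norm on $D$. Fix $M<\infty$, a function $z_0\in C(D)$ with $\|z_0\|\le M$, and $\delta\in(0,1/4)$. Put
$$
E=\{\|Z-z_0\|\le\delta\},\qquad w=\ddot\psi\circ z_0,\qquad w_i=w(x_i),\qquad W=\operatorname{diag}(w_i).
$$
Let $\psi_i$ be the $C^2$ function that equals $\psi$ on $[z_0(x_i)-4\delta,\,z_0(x_i)+4\delta]$ and has constant second derivative on each side of that interval. There is a constant $C_M$ such that
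$$
|\ddot\psi_i(z)/w_i-1|\le\rho:=C_M\delta\qquad\text{for all real }z. \tag{2}
$$
We always take $\delta$ small enough that $\rho\le1/4$. Define
$$
\tilde L_n(t)=\int\exp\Bigl\{\sum_{i\le n}\bigl(y_iz_i-\psi_i(z_i)\bigr)\Bigr\}\,\Pi_t(dz),\qquad\tilde\ell_n=\log\tilde L_n .
$$

**Remark.** It would be natural to go further and make each $\psi_i$ exactly quadratic. A formal calculation suggests that this shifts the maximizer by order $n^{-2\nu/(2\nu+d)}$. That is not negligible against $m^{-1/2}$ when $\nu\le d/4$, a range that includes the exponential covariance in the plane. The calculation plays no part in the proofs. We use the Gaussian approximation only up to errors of order $\delta m$, and the finer centering comes from a change of measure.

## 4. Proof of Theorem 1

Section 4.1 states the lemmas, Section 4.2 proves part (i), and Section 4.3 deduces part (ii).

### 4.1. Technical lemmas

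Constants $c$ and $C$, and those implicit in $O(\delta)$, may depend on the model and on $M$. They do not depend on $n$, $\delta$ or $z_0$. A statement holds *with high probability on $E$* if the $\mathbb P_{\theta_n}$ probability that $E$ occurs and the statement fails tends to zero, for fixed $z_0$ and $\delta$.

The first lemma shows that large errors of $\hat Z$ are very unlikely under every parameter value.

**Lemma 1.** *For all positive $\delta$, $M$ and $A$,*
$$
\sup_{t\in\Theta}\mathbb P_t\bigl\{\|\hat Z-Z\|>\delta,\ \|\hat Z\|\wedge\|Z\|\le M\bigr\}=O(n^{-A}).
$$
*In particular, $\|\hat Z-Z\|\to0$ in probability, uniformly over $\Theta$.*

The second lemma identifies the information. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $W^{1/2}K_nW^{1/2}$, and put
$$
p_k(t)=\frac{e^t\lambda_k}{1+e^t\lambda_k},\qquad P_t=\operatorname{diag}(p_k(t)).
$$

**Lemma 2.** *Uniformly in $t\in\Theta$,*
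$$
\sum_kp_k(t)\le Cm\qquad\text{and}\qquad\frac1{2m}\sum_kp_k(t)^2\to I(t,z_0).
$$

The third lemma is deterministic. It controls a nearly Gaussian integral, and its bound involves $\operatorname{tr}P_t$ rather than the dimension $n$.

**Lemma 3.** *Let $Y,\zeta^*\in\mathbb R^n$. Let $R$ be a $C^2$ function on $\mathbb R^n$ with $\nabla R(\zeta^*)=0$ and $\|\nabla^2R\|_{\rm op}\le\rho\le1/4$. For a standard normal vector $\xi$, define*
$$
\zeta_t=P_tY+P_t^{1/2}\xi,\qquad F(t)=\log\mathbb E\,e^{-R(\zeta_t)},
$$
$$
T(t)=\operatorname{tr}P_t+|P_tY-\zeta^*|^2+|P_t(\mathrm{Id}-P_t)Y|^2 .
$$
*Then $|F'(t)|+|F''(t)|\le C\rho\,T(t)$. Under the law of $\xi$ tilted by $e^{-R(\zeta_t)}$, the mean of $|\zeta_t-\zeta^*|^2$ is at most $C\,T(t)$. Here $C$ is an absolute constant.*

Lemmas 2 and 3 determine the shape of the surrogate likelihood. Let $\tilde\Pi_t$ be the probability measure proportional to the integrand of $\tilde L_n(t)$.

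**Lemma 4.** *With high probability on $E$, the following hold for all $t\in\Theta$:*
$$
\bigl|\tilde\ell_n'(t)-m(e^{\theta_n-t}-1)I(t,z_0)\bigr|\le C\delta m, \tag{3}
$$
$$
\bigl|\tilde\ell_n''(t)+mI(\theta_n,z_0)\bigr|\le C(\delta+|t-\theta_n|)\,m, \tag{4}
$$
$$
\int\max_i|z_i-Z(x_i)|^2\,\tilde\Pi_t(dz)\le Cm. \tag{5}
$$

The last lemma is the change of measure that links the two likelihoods.

**Lemma 5.** *With high probability on $E$:*

(i) *$L_n(t)\le\tilde L_n(t)+n^{-3}L_n(\theta_n)$ for all $t\in\Theta$.*

(ii) *If $J\subset\Theta$ is an interval containing $\theta_n$ on which $\tilde L_n\ge n^{-1/2}\tilde L_n(\theta_n)$, then $\sup_J|\ell_n-\tilde\ell_n|\le C/(\delta n)$.*

### 4.2. Proof of Theorem 1 with correctly specified mean and range

Define the statistics
$$
\Delta_n=\tfrac12\bigl\{\ell_n(\theta_n+m^{-1/2})-\ell_n(\theta_n-m^{-1/2})\bigr\},\qquad I_n=I(\theta_n,\hat Z).
$$
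By Lemma 1, $I_n-I(\theta,Z)\to0$ in probability. The proof has three steps.

**Step 1.** We show that $\Delta_n=O_P(1)$ and that, for each $H<\infty$,
$$
\sup_{|h|\le H}\Bigl|\ell_n(\theta_n+h/\sqrt m)-\ell_n(\theta_n)-h\Delta_n+\tfrac12h^2I_n\Bigr|\to0 \tag{6}
$$
in $\mathbb P_{\theta_n}$ probability.

Fix $\varepsilon\in(0,1)$. Choose a compact set in $C(D)$ that contains $Z$ with probability at least $1-\varepsilon$ under every $\mathbb P_t$, $t\in\Theta$. Let $M$ bound the norms of its elements. Cover it by finitely many balls of radius $\delta$ with centers in the set.

Likelihood ratios have mean one. Therefore the event
$$
\mathcal A=\bigl\{L_n(\theta_n\pm m^{-1/2})\le\varepsilon^{-1}L_n(\theta_n)\text{ for both signs}\bigr\}
$$
has probability at least $1-2\varepsilon$. Outside a set of probability $3\varepsilon+o(1)$, we may thus assume that $\mathcal A$ occurs, that $E$ occurs for one of the centers $z_0$, that $\|\hat Z-z_0\|\le2\delta$, and that the conclusions of Lemmas 4 and 5 hold.

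Put $\tilde\Delta=\tilde\ell_n'(\theta_n)/\sqrt m$. By (4),
$$
\tilde\ell_n(\theta_n+h/\sqrt m)-\tilde\ell_n(\theta_n)=h\tilde\Delta-\tfrac12h^2\bigl\{I(\theta_n,z_0)+O(\delta+|h|/\sqrt m)\bigr\}. \tag{7}
$$
For $|h|\le1$ with $h\tilde\Delta\ge0$, the right side is at least $|h\tilde\Delta|-C$. Lemma 5(ii) therefore applies to that range of $h$. It follows that one of the two ratios in the definition of $\mathcal A$ is at least $\exp(|\tilde\Delta|-C)$. Hence
$$
|\tilde\Delta|\le B:=C+\log(1/\varepsilon).
$$

The right side of (7) is now bounded on $|h|\le H$, so Lemma 5(ii) applies to this whole range. Thus (7) holds for $\ell_n$ as well, with an added error $o(1)$. Taking $h=\pm1$ gives $\Delta_n=\tilde\Delta+O(\delta)+o(1)$. Also $I_n=I(\theta_n,z_0)+O(\delta)$.

The supremum in (6) is therefore at most $C(1+H^2)\delta+o(1)$. Neither $C$ nor $B$ depends on $\delta$, and $\delta$ and $\varepsilon$ are arbitrary. This proves both claims.

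**Step 2.** We locate the global maximizer, working on the same event.

Since $I(t,z_0)\ge c$, inequality (4) supplies an $r>0$ such that $\tilde\ell_n''\le-cm$ on $|t-\theta_n|\le r$, once $\delta$ is small. Decrease $\delta$ further if necessary. Then (3) shows that $\tilde\ell_n'(t)$ has the sign of $\theta_n-t$ on the rest of $\Theta$. Because $\Theta$ is bounded, these two facts give
$$
\tilde\ell_n(\theta_n+h/\sqrt m)-\tilde\ell_n(\theta_n)\le B|h|-ch^2
$$
whenever $\theta_n+h/\sqrt m\in\Theta$, with a smaller $c$. By Lemma 5, for all such $h$ and all large $n$,
$$
\frac{L_n(\theta_n+h/\sqrt m)}{L_n(\theta_n)}\le2\exp(B|h|-ch^2)+n^{-3}.
$$
The right side is less than one outside a bounded range of $h$. Hence $\sqrt m(\hat\theta_n-\theta_n)=O_P(1)$.

Since $1/I_n=O_P(1)$, the uniform expansion (6) now yields
$$
\sqrt m(\hat\theta_n-\theta_n)=\Delta_n/I_n+o_P(1),\qquad2\{\ell_n(\hat\theta_n)-\ell_n(\theta_n)\}=\Delta_n^2/I_n+o_P(1). \tag{8}
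$$

**Step 3.** It remains to find the limit law of $\Delta_n$. Any bias due to the link would appear in this law. We determine it by a change of measure, using a device of Sweeting (1980).

Fix $h$. Put $\theta_n'=\theta_n+h/\sqrt m$ and $\Lambda_n=L_n(\theta_n')/L_n(\theta_n)$. Step 1, applied to the sequence $\theta_n'$, shows that $\log\Lambda_n$ is tight under $\mathbb P_{\theta_n'}$. For every $b$,
$$
\mathbb E_{\theta_n}\Lambda_n1\{\Lambda_n>b\}=\mathbb P_{\theta_n'}\{\Lambda_n>b\}.
$$
Hence $\Lambda_n$ is uniformly integrable under $\mathbb P_{\theta_n}$.

Let $\varphi$ be a bounded Lipschitz function on $C(D)$, extended to a bounded Lipschitz function on the bounded functions on $D$. The estimator $\hat Z$ depends only on the data. By Lemma 1 and uniform integrability,
$$
\mathbb E_{\theta_n}\Lambda_n\varphi(Z)=\mathbb E_{\theta_n}\Lambda_n\varphi(\hat Z)+o(1)=\mathbb E_{\theta_n'}\varphi(\hat Z)+o(1)\to\mathbb E_\theta\varphi(Z). \tag{9}
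$$
The last limit holds because the law of $Z$ under $\mathbb P_t$ is weakly continuous in $t$.

The pair $(\Delta_n,Z)$ is tight. Let $(\Delta,Z)$ be its limit along a subsequence. By (6) and (9),
$$
\mathbb E\Bigl[\exp\bigl\{h\Delta-\tfrac12h^2I(\theta,Z)\bigr\}\varphi(Z)\Bigr]=\mathbb E\varphi(Z)
$$
for all $h$ and $\varphi$. Thus, almost surely,
$$
\mathbb E[e^{h\Delta}\mid Z]=\exp\{h^2I(\theta,Z)/2\}\qquad\text{for all rational }h.
$$
Given $Z$, the variable $\Delta$ is therefore normal with mean zero and variance $I(\theta,Z)$. The limit does not depend on the subsequence, so
$$
(\Delta_n,I_n,Z)\rightsquigarrow\bigl(I(\theta,Z)^{1/2}\mathcal N,\ I(\theta,Z),\ Z\bigr). \tag{10}
$$
Part (i) follows from (8) and (10).

### 4.3. Proof of Theorem 1 with misspecified mean and range

We use two known facts. By the Cameron–Martin theorem, shifting the mean by an element of $H^\alpha(D)$ produces an equivalent law on $C(D)$. By Theorem 2 of Zhang (2004), when $d\le3$, two centered Matérn laws with the same $\nu$ and the same $\sigma^2\kappa^{2\nu}$ are equivalent.

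The conditional law of the data given $Z$ is unchanged. The true joint law of $(Z,y_1,\dots,y_n)$ therefore has a density $g(Z)$ with respect to $\mathbb P_\theta$, and $g$ does not depend on $n$. In particular, the $o_P(1)$ terms in (8) remain $o_P(1)$.

Let $\varphi$ be bounded and continuous. Approximate $g$ in $L^1$ by bounded continuous functions and apply (10), to get
$$
\mathbb E_\theta\,\varphi(\Delta_n,I_n,Z)g(Z)\to\mathbb E_\theta\,\varphi\bigl(I(\theta,Z)^{1/2}\mathcal N,I(\theta,Z),Z\bigr)g(Z).
$$
This is (10) under the true law, and part (ii) follows. ∎

## 5. Proof of Theorem 2

Take $\theta_n=\theta$. The statistics $\Delta_n$ and $I_n$ satisfy (6) and (10), and $I(\theta,Z)>0$ almost surely. This is the definition of local asymptotic mixed normality.

We invoke the local asymptotic minimax theorem for such models [Jeganathan (1983); see also Le Cam and Yang (2000), Chapter 6]. It states that, when the limiting information is $I>0$, the local minimax risk for a symmetric loss that increases with distance is asymptotically at least the expected loss of $I^{-1/2}\mathcal N$. This is the asserted inequality.

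For the equality, fix $H$. Choose $\theta_n$ with $|\theta_n-\theta|\le H/\sqrt m$ at which the risk of $\hat\theta_n$ is within $1/n$ of its supremum. By Theorem 1(i), that risk converges to the right side of the bound. ∎

## 6. Proofs of technical lemmas

### 6.1. Proof of Lemma 1

Put $b=\delta/4$ and $\gamma=\min(\nu,1/2)$. Uniformly over $\Theta$, the increments of $Z-\mu$ have variance at most $C|x-x'|^{2\gamma}$. Dudley's bound and Gaussian concentration then show that $Z$ oscillates by at most $b$ on each of the $N^d$ cubes, except with probability $O(N^d\exp(-c_\delta N^{2\gamma}))$. Assume that this oscillation bound holds.

Suppose that $Z(x)>\hat Z(x)+\delta$ at a point $x$ of a cube $Q$, and that one of these two values lies in $[-M,M]$. Then there is an integer multiple $s$ of $b$, with $|s|\le M+\delta$, such that
$$
\hat Z(x)<s\qquad\text{and}\qquad\inf_QZ\ge s+b.
$$
For large $n$, the first inequality implies $\bar y_Q\le\dot\psi(s)$.

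If $y$ has canonical parameter $z\ge s+b$, convexity of $\psi$ gives
$$
\mathbb E\,e^{-b(y-\dot\psi(s))}=e^{\psi(z-b)-\psi(z)+b\dot\psi(s)}\le e^{\psi(s)-\psi(s+b)+b\dot\psi(s)}\le e^{-c_\delta},
$$
where $c_\delta>0$. By (X), the cube contains at least $cn^{1-a}$ sites. Given $Z$ with $\inf_QZ\ge s+b$, the event $\bar y_Q\le\dot\psi(s)$ therefore has probability at most $\exp(-c\,c_\delta n^{1-a})$.

Sum over $Q$ and the finitely many values of $s$. Errors of the opposite sign are handled in the same way. ∎

### 6.2. Proof of Lemma 2

Let $\mathbb H$ be the space $H^\alpha(\mathbb R^d)$, normed so that its reproducing kernel is $K$. The $\lambda_k$ are the nonzero eigenvalues of the first of the two quadratic forms
$$
q_n(u)=\sum_iw_iu(x_i)^2,\qquad q(u)=n\int_Dwf\,u^2,\qquad u\in\mathbb H.
$$

For a cube $Q$ of the partition into $N^d$ cubes, let $|u|_{\alpha,Q}$ be the top-order Sobolev–Slobodeckij seminorm. Put
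$$
S_Q(u)=\|u\|_{L^2(Q)}^2+N^{-2\alpha}|u|_{\alpha,Q}^2 .
$$
We have $\sum_Q|u|_{\alpha,Q}^2\le C\|u\|_{\mathbb H}^2$. Fix $0<\gamma<\min(\nu,1)$. The Sobolev embedding on the unit cube, after rescaling, gives for $x,x'\in Q$
$$
u(x)^2\le CN^dS_Q(u),\qquad|u(x)-u(x')|^2\le C(N|x-x'|)^{2\gamma}N^dS_Q(u). \tag{11}
$$

*The trace bound.* Let $\mathbb H_0$ consist of those $u$ that are orthogonal in $L^2(Q)$, for every $Q$, to the polynomials of degree less than $\alpha$. Its codimension $k_0$ is at most $Cm$. For $u\in\mathbb H_0$, the Bramble–Hilbert inequality [Dupont and Scott (1980)] gives $\|u\|_{L^2(Q)}\le CN^{-\alpha}|u|_{\alpha,Q}$. By (11),
$$
\sup_Du^2\le CN^{d-2\alpha}\|u\|_{\mathbb H}^2 .
$$
The restriction of $q_n$ to $\mathbb H_0$ therefore has trace at most $CnN^{d-2\alpha}\le Cm$. Arrange the eigenvalues in decreasing order. By interlacing, $\sum_{k>k_0}\lambda_k\le Cm$. Since $p_k(t)\le\min(1,e^t\lambda_k)$, the first assertion follows.

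*The limit.* Divide each $Q$ into $j^d$ subcubes. By (11) and the continuity of $w$, the oscillation of $wu^2$ on a subcube is at most $(Cj^{-\gamma}+o(1))N^dS_Q(u)$. Condition (X) then gives
$$
|q_n(u)-q(u)|\le(Cj^{-\gamma}+o(1))\,n\sum_QS_Q(u).
$$
The function $wf$ is bounded below, $nN^{-2\alpha}\le1$, and $j$ is arbitrary. Hence there are numbers $\epsilon_n\to0$ such that
$$
|q_n(u)-q(u)|\le\epsilon_n\bigl(q(u)+\|u\|_{\mathbb H}^2\bigr)\qquad\text{for all }u\in\mathbb H. \tag{12}
$$

The form $q/n$ has the same nonzero eigenvalues as the integral operator on $L^2(D)$ with kernel $\sqrt{(wf)(x)}\,K(x,x')\sqrt{(wf)(x')}$. By the eigenvalue asymptotics of Widom (1963), the number of these eigenvalues above $s$ is asymptotic to $\beta s^{-a}$ as $s\downarrow0$, where
$$
\beta=(2\pi)^{-d}v_d\int_D(wf)^a .
$$
The min–max principle and (12) now give
$$
m^{-1}\#\{k:e^t\lambda_k>s\}\to\beta e^{at}s^{-a}\qquad\text{for each }s>0.
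$$
By the trace bound, the left side is at most $C(1+1/s)$. Dominated convergence yields
$$
\frac1{2m}\sum_kp_k(t)^2=\int_0^\infty\frac{\#\{k:e^t\lambda_k>s\}}{m}\,\frac{s\,ds}{(1+s)^3}\ \to\ \beta e^{at}\int_0^\infty\frac{s^{1-a}\,ds}{(1+s)^3}.
$$
The last integral equals $\frac12\Gamma(2-a)\Gamma(1+a)=\pi a(1-a)/(2\sin\pi a)$, so the limit is $I(t,z_0)$. The convergence is uniform because the left side increases with $t$ and the limit is continuous. ∎

### 6.3. Proof of Lemma 3

Writing the integral in terms of $\xi$ is the standardization that Christensen, Roberts and Sköld (2006) use for simulation in these models. Drop the index $t$, and write $\tilde{\mathbb E}$ and $\widetilde{\operatorname{var}}$ for moments under the tilted law.

The negative log-density of $\xi$ under that law has Hessian $\mathrm{Id}+P^{1/2}(\nabla^2R)P^{1/2}\succeq\frac12\mathrm{Id}$. The inequality of Brascamp and Lieb (1976) therefore gives, for $C^1$ functions $\varphi$ of $\xi$,
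$$
\widetilde{\operatorname{var}}\,\varphi\le2\,\tilde{\mathbb E}|\nabla\varphi|^2. \tag{13}
$$

Put $V=\tilde{\mathbb E}|\zeta-\zeta^*|^2$, and note that $|\nabla R(\zeta)|\le\rho|\zeta-\zeta^*|$. Integration by parts gives $\tilde{\mathbb E}\xi=-\tilde{\mathbb E}P^{1/2}\nabla R(\zeta)$. Hence $|\tilde{\mathbb E}\xi|^2\le\rho^2V$. Applying (13) to each coordinate of $\xi$, we get
$$
\tilde{\mathbb E}|P^{1/2}\xi|^2\le2\operatorname{tr}P+\rho^2V.
$$
Consequently $V\le2|PY-\zeta^*|^2+4\operatorname{tr}P+2\rho^2V$. Thus $V\le CT$ and $\tilde{\mathbb E}|P^{1/2}\xi|^2\le CT$.

Since $p_k'=p_k(1-p_k)$, the derivatives of $\zeta$ in $t$ are
$$
\zeta'=P(\mathrm{Id}-P)Y+\tfrac12(\mathrm{Id}-P)P^{1/2}\xi,
$$
$$
\zeta''=(\mathrm{Id}-2P)P(\mathrm{Id}-P)Y+\tfrac14(\mathrm{Id}-P)(\mathrm{Id}-3P)P^{1/2}\xi .
$$
Therefore $\tilde{\mathbb E}|\zeta'|^2+\tilde{\mathbb E}|\zeta''|^2\le CT$.

The bound on $\nabla^2R$ justifies differentiation under the integral sign, which gives
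$$
F'=-\tilde{\mathbb E}[\nabla R\cdot\zeta'],\qquad
F''=-\tilde{\mathbb E}\bigl[\zeta'\cdot(\nabla^2R)\zeta'+\nabla R\cdot\zeta''\bigr]+\widetilde{\operatorname{var}}(\nabla R\cdot\zeta').
$$
By the Cauchy–Schwarz inequality, both expectations are at most $C\rho T$ in absolute value. The gradient of $\nabla R\cdot\zeta'$ with respect to $\xi$ is
$$
P^{1/2}(\nabla^2R)\zeta'+\tfrac12(\mathrm{Id}-P)P^{1/2}\nabla R .
$$
Its norm is at most $\rho(|\zeta'|+|\zeta-\zeta^*|)$. By (13), the variance term is at most $C\rho^2T$. ∎

### 6.4. Proof of Lemma 4

*Reduction to a Gaussian likelihood.* Write $z_i^*=Z(x_i)$. Choose a nonrandom orthogonal matrix $U$ with $UW^{1/2}K_nW^{1/2}U^\top=\operatorname{diag}(\lambda_k)$. Put
$$
\zeta=UW^{1/2}(z-\mu_n),\qquad\zeta^*=UW^{1/2}(z^*-\mu_n),
$$
$$
\eta=UW^{-1/2}\bigl(y-\dot\psi(z^*)\bigr),\qquad Y=\zeta^*+\eta,
$$
and define
$$
R(\zeta)=\sum_i\Bigl\{\psi_i(z_i)-\psi_i(z_i^*)-\dot\psi_i(z_i^*)(z_i-z_i^*)-\tfrac12w_i(z_i-z_i^*)^2\Bigr\}.
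$$
By (2), $R$ satisfies the assumptions of Lemma 3.

On $E$ we have $\dot\psi_i(z_i^*)=\dot\psi(z_i^*)$. The exponent in $\tilde L_n$ therefore equals $-\frac12|Y-\zeta|^2-R(\zeta)$, up to a term that does not involve $z$. Under $\Pi_t$ the $\zeta_k$ are independent $N(0,e^t\lambda_k)$ variables. Completing the square gives
$$
\tilde\ell_n(t)=\text{const}+G(t)+F(t),
$$
where $F$ is as in Lemma 3 and
$$
G(t)=-\tfrac12\sum_k\bigl\{\log(1+e^t\lambda_k)+(1-p_k(t))Y_k^2\bigr\}.
$$
The tilted law of $\zeta_t$ in Lemma 3 is the law of $\zeta$ under $\tilde\Pi_t$.

*Quadratic forms.* Write $s_k=e^{\theta_n}\lambda_k$ and $\bar p_k=p_k(\theta_n)$, so that $(1-\bar p_k)s_k=\bar p_k$. Uniformly over $\Theta$, we have $p_k(t)\asymp\bar p_k$ and $1-p_k(t)\asymp1-\bar p_k$.

Under $\mathbb P_{\theta_n}$ the $\zeta_k^*$ are independent $N(0,s_k)$ variables. Given $Z$, on $E$, the coordinates of $U^\top\eta$ are independent and centered. Their variances are within $\rho$ of one, and their fourth moments are bounded. For nonrandom numbers $b_k$, Lemma 2 gives three facts.

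- If $|b_k|\le C(1-\bar p_k)$, then $\sum b_k(\zeta_k^*)^2$ has mean $\sum b_ks_k$ and variance $2\sum b_k^2s_k^2\le Cm$.
- Under the same condition, $\mathbb E\,1_E\bigl(\sum b_k\zeta_k^*\eta_k\bigr)^2\le2\sum b_k^2s_k\le Cm$.
- If $|b_k|\le C\bar p_k$, then on $E$ the conditional mean of $\sum b_k\eta_k^2$ is within $\rho\sum|b_k|\le C\delta m$ of $\sum b_k$. Its conditional variance is at most $C\sum b_k^2\le Cm$.

Since $P_tY-\zeta^*=P_t\eta-(\mathrm{Id}-P_t)\zeta^*$, Chebyshev's inequality shows that, with high probability on $E$,
$$
\sup_{t\in\Theta}T(t)\le C\sum_k\bigl\{\bar p_k+(1-\bar p_k)(\zeta_k^*)^2+\bar p_k\eta_k^2\bigr\}\le Cm.
$$
Lemma 3 now gives (5), together with
$$
\sup_{\Theta}\bigl(|F'|+|F''|\bigr)\le C\delta m. \tag{14}
$$
The same three facts show that, if $|b_k|\le C\bar p_k(1-\bar p_k)$, then with high probability on $E$,
$$
\sum_kb_kY_k^2=\sum_kb_k(1+s_k)+O(\delta m). \tag{15}
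$$

*Derivatives of $G$.* Writing $p_k$ for $p_k(t)$, we have
$$
G'=\tfrac12\sum_k\bigl\{p_k(1-p_k)Y_k^2-p_k\bigr\},\qquad G''=\tfrac12\sum_kp_k(1-p_k)\bigl\{(1-2p_k)Y_k^2-1\bigr\}.
$$
Put $\gamma_t=e^{\theta_n-t}-1$, so that $(1-p_k)(1+s_k)=1+\gamma_tp_k$. For each fixed $t$, formula (15) gives
$$
G'(t)=\tfrac12\gamma_t\sum_kp_k^2+O(\delta m),
$$
$$
G''(t)=-\tfrac12\sum_kp_k^2+\tfrac12\gamma_t\sum_kp_k^2(1-2p_k)+O(\delta m).
$$
With Lemma 2, these prove (3) and (4) for $G$ at the points of a finite grid of mesh $\delta$. By (15) again,
$$
\sup_\Theta\bigl(|G''|+|G'''|\bigr)\le C\sum_k\bar p_k(1-\bar p_k)(1+Y_k^2)\le Cm
$$
with high probability on $E$. The bounds therefore extend from the grid to all of $\Theta$. Adding (14) completes the proof. ∎

### 6.5. Proof of Lemma 5

For $r>0$, let $\mathcal B_r=\{z\in\mathbb R^n:\max_i|z_i-z_0(x_i)|\le r\}$. Let $A(r,t)$ be the integral defining $\tilde L_n(t)$, restricted to $\mathcal B_r$. For $r\le4\delta$, it is also the corresponding part of $L_n(t)$. Put
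$$
\Xi(t)=L_n(t)-A(3\delta,t),\qquad\mathcal Y=\{\|\hat Z-z_0\|\le2\delta\}.
$$
The event $\mathcal Y$ depends only on the data. By Lemma 1, it holds with high probability on $E$.

*Part (i).* We do not bound the discarded part $\Xi(t)$ directly. Because $L_n(\theta_n)$ is the density of the data, its expected ratio to $L_n(\theta_n)$ is a probability under the other measure $\mathbb P_t$:
$$
\mathbb E_{\theta_n}\frac{1_{\mathcal Y}\,\Xi(t)}{L_n(\theta_n)}=\mathbb P_t\bigl\{\mathcal Y,\ (Z(x_i))_{i\le n}\notin\mathcal B_{3\delta}\bigr\}=O(n^{-9}).
$$
Identities of this kind are standard in Bayesian consistency proofs. The last bound is Lemma 1, since the event forces $\|\hat Z-Z\|>\delta$ and $\|\hat Z\|\le M+1$.

The score of the family $\Pi_t$ is distributed as $(\chi_n^2-n)/2$, which has variance $n/2$. The same identity and the Cauchy–Schwarz inequality therefore give
$$
\mathbb E_{\theta_n}\frac{1_{\mathcal Y}\,|\Xi'(t)|}{L_n(\theta_n)}=O(n^{1/2}n^{-9/2})=O(n^{-4}),
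$$
uniformly over $\Theta$. Now $\sup_\Theta\Xi\le\Xi(\theta_n)+\int_\Theta|\Xi'|$. By Markov's inequality, with high probability on $E$,
$$
\sup_{t\in\Theta}\Xi(t)\le n^{-3}L_n(\theta_n). \tag{16}
$$
Since $A(3\delta,t)\le\tilde L_n(t)$, this proves (i).

*Part (ii).* Assume (5) and (16). Call $t$ *good* if $A(3\delta,t)\ge n^{-1}L_n(\theta_n)$. For good $t$,
$$
A(4\delta,t)\le L_n(t)\le(1+n^{-2})A(3\delta,t).
$$
The measure $\tilde\Pi_t$ has a log-concave density, and the set $\{(z,r):z\in\mathcal B_r\}$ is convex. Marginals of log-concave functions are log-concave [Prékopa (1973)], so $\log A(r,t)$ is concave in $r$. Consequently
$$
A(n,t)\le(1+n^{-2})^{n/\delta}A(3\delta,t)\le e^{1/(\delta n)}A(3\delta,t).
$$
By (5) and Markov's inequality, $\tilde\Pi_t(\mathcal B_n^c)\le Cm/n^2\le C/n$. At every good $t$, the logarithms of $A(3\delta,t)$, $L_n(t)$ and $\tilde L_n(t)$ therefore differ by at most $C/(\delta n)$.

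It remains to show that every point of $J$ is good. The good points form a closed subset of $J$, and $\theta_n$ is good by (16). At a good point $t\in J$, for large $n$,
$$
A(3\delta,t)\ge\tfrac12\tilde L_n(t)\ge\tfrac12n^{-1/2}\tilde L_n(\theta_n)\ge\tfrac14n^{-1/2}L_n(\theta_n)>n^{-1}L_n(\theta_n).
$$
By continuity, the good points also form an open subset of $J$. Since $J$ is connected, they fill $J$. ∎
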